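\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Mb}{\overline{\mathcal M}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}

\title[Simply connected rigid surfaces]{On simply connected rigid surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bauer and Catanese asked whether an infinitesimally rigid surface of general type can fail to be aspherical. We show that it can be simply connected. We construct (i) infinitely many simply connected surfaces with ample canonical class and $H^1(S,T_S)=0$, on which the absolute Galois group acts faithfully, and (ii) infinitely many simply connected rigid surfaces of general type on a line parallel to the Bogomolov--Miyaoka--Yau line. The building blocks are products of triangle curves and a ball quotient branched along the complete quadrangle.
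\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact complex surface. It is called \emph{rigid} if all of its sufficiently small deformations are isomorphic to $S$, and \emph{infinitesimally rigid} if
\[
H^1(S,T_S)=0 .
\]
The second property implies the first. Bauer and Catanese \cite{BC} proved that a rigid surface is a del Pezzo surface of degree at least $5$, an Inoue surface, or a minimal surface of general type. Rigid surfaces of general type are the isolated points of the moduli space.

The classical examples of general type are ball quotients and irreducible quotients of the bidisk \cite{CV}, the Mostow--Siu surfaces, and Beauville surfaces. The Hirzebruch--Kummer coverings of exponent at least $4$ branched along the complete quadrangle were added in \cite{BC}. In view of these examples, Bauer and Catanese asked whether there is an infinitesimally rigid surface of general type that is not aspherical \cite[Question 1.5]{BC}. Frapporti and Gleissner \cite{FG} answered the analogous question in dimensions at least $3$. Bauer and Pignatelli \cite{BP} found regular surfaces that are rigid but not infinitesimally rigid, and an example with ample canonical class followed in \cite{BBP}. Stover and Urz\'ua \cite{SU} constructed rigid surfaces with $b_1=4$ whose slopes $c_1^2/\chi$ tend to the Bogomolov--Miyaoka--Yau bound $9$. To our knowledge, del Pezzo surfaces have remained the only known simply connected rigid surfaces.

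We show that there are many others.

\begin{theorem}\label{main1}
There are infinitely many pairwise non-homeomorphic smooth projective surfaces $S$ such that
\[
\pi_1(S)=1,\qquad K_S\text{ is ample},\qquad H^1(S,T_S)=0 .
\]
For every nontrivial $\sigma\in\Gal(\overline\QQ/\QQ)$ there is such a surface, defined over $\overline\QQ$, that is not isomorphic to its conjugate $S^\sigma$.
\end{theorem}

This answers the question of Bauer and Catanese. The second assertion is the simply connected counterpart of a theorem of Gonz\'alez-Diez and Jaikin-Zapirain on Beauville surfaces \cite{GJ}. The slopes of our examples tend to $8$. The next theorem replaces $b_1=4$ in \cite{SU} by $\pi_1=1$.

\begin{theorem}\label{main2}
There are an integer $c$ and infinitely many pairwise non-homeomorphic minimal surfaces of general type that are simply connected, rigid, and satisfy
\[
c_1^2=9\chi-c .
\]
These surfaces are not infinitesimally rigid.
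\end{theorem}

Simply connected surfaces with slopes tending to $9$ were first constructed, without any rigidity statement, by Roulleau and Urz\'ua \cite{RU}.

The starting point for Theorem~\ref{main2} comes from the work of Akhmedov and Sakall{\i} \cite{AS} on symplectic geography. They take a fibered ball quotient branched along the complete quadrangle and find a curve that carries its fundamental group. A symplectic sum along that curve kills the group and retains enough of the signature. In both of our constructions, we twist a fibration by a finite group acting on the fiber. This creates a few quotient singularities, whose local groups kill the fundamental group of the fiber through commutators. If the fiber has large gonality, no deformation of these singularities extends to the whole surface.

Several ingredients are borrowed. The use of sections of $\Omega^1\otimes K$ to obstruct local deformations is due, for nodes, to Bauer and Pignatelli \cite{BP}. Fundamental groups of quotients of products of curves are computed by the same method in \cite{BCGP}. Base change of fibered ball quotients goes back to Sommese \cite{So}.

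Section~\ref{ball} describes the ball quotient and its fibration. Section~\ref{tools} collects the facts we need about quotient surfaces. Theorems~\ref{main1} and~\ref{main2} are proved in Sections~\ref{conI} and~\ref{conII}, respectively. Section~\ref{conI} does not use Section~\ref{ball}.

\section{A ball quotient branched along the complete quadrangle}\label{ball}

We write $\BB$ for the unit ball in $\CC^2$ and $\HH$ for the upper half plane. The gonality $\gon(C)$ of a curve is the least degree of a nonconstant map $C\to\PP^1$. If $C$ dominates $C'$, then $\gon(C)\ge\gon(C')$.

\subsection{The lattice}
The blow-up of $\PP^2$ at the vertices of a complete quadrangle is the moduli space $\Mb_{0,5}$. The six lines and four exceptional curves are its boundary curves $D_{ij}$. Put $\mu=\frac1{12}(5,5,5,3,6)$ and give $D_{ij}$ the weight $m_{ij}=(1-\mu_i-\mu_j)^{-1}$. Thus
\[
m_{ij}=6,\qquad m_{i4}=3,\qquad m_{i5}=12,\qquad m_{45}=4\qquad(i,j\le3).
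\]
All weights are positive integers. By Deligne and Mostow \cite{DM}, the resulting orbifold is $\Gamma_0\backslash\BB$ for a cocompact lattice $\Gamma_0\subset\mathrm{PU}(2,1)$. The transposition $(12)$ preserves the weights. Its lifts to $\BB$ generate a lattice $\Gamma$ containing $\Gamma_0$ with index two.

\subsection{The fibration}
Forgetting the fifth point gives a fibration $\Mb_{0,5}\to\Mb_{0,4}$. Its general fiber is a sphere with cone points of orders $12,12,12,4$. Let $N\subset\Gamma_0$ be the image of the orbifold fundamental group of this fiber.

\begin{lemma}\label{fib}
The group $N$ is normal in $\Gamma$, and $\Gamma/N$ acts on $\CC$ as a crystallographic group. There is an equivariant holomorphic map $\varphi:\BB\to\CC$ with the following properties.
\begin{itemize}
\item[(i)] Off a discrete invariant set $\Sigma\not\ni0$, the map $\varphi$ is a locally trivial submersion with connected fibers. Every fiber has a component of multiplicity one.
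\item[(ii)] The stabilizer $\widehat N$ of $0$ acts on $\CC$ by $\pm1$ and acts faithfully on $\varphi^{-1}(0)$. It is generated by elements $u,v\notin N$ of orders $24$ and $8$. They rotate $\varphi^{-1}(0)$ about fixed points through $2\pi/24$ and $2\pi/8$.
\item[(iii)] Every $N$-conjugate of $u^2$ or $v^2$ has a fixed point in every fiber of $\varphi$. These conjugates generate a normal subgroup $N_0$ of $\Gamma$, and both $N/N_0$ and $H_1(N_0;\ZZ)$ are finite.
\end{itemize}
\end{lemma}

\begin{proof}
Over $\mathcal M_{0,4}$ the fibration is locally trivial. Each of the three singular fibers consists of two reduced curves, of weights $6$ and $3$. Hence $\Gamma_0/N$ is the Euclidean triangle group $(3,3,3)$. The fibration lifts to a map $\varphi$ of orbifold universal covers, and it is equivariant for $(12)$. Let $\Sigma$ be the set of points above the three cone points. The other fibers of $\varphi$ are connected by the definition of $N$. The fibers over $\Sigma$ have components of multiplicities $2$ and $1$.

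The transposition fixes one point of $\mathcal M_{0,4}$, and we place the origin of $\CC$ above it. On the corresponding fiber it exchanges the marked points $1,2$ and fixes $3,4$. So $\widehat N\backslash\varphi^{-1}(0)$ is a sphere with cone points of orders $12,24,8$. We take for $u$ and $v$ the standard generators at the last two.

The elements $u^2$ and $v^2$ are complex reflections with mirrors above $D_{35}$ and $D_{45}$. These two curves are sections, so they pull back to sections of $N\backslash\BB\to\CC$. Therefore $N$ is transitive on the mirrors above each of them, and each mirror maps onto $\CC$. Since $\Gamma$ preserves both families of mirrors, $N_0$ is normal in $\Gamma$. The group $N$ is generated by four elements of finite order with product one, and two of them lie in $N_0$. Hence $N/N_0$ is finite cyclic. It follows that $N_0$ is finitely generated. As it is generated by torsion, its abelianization is finite.
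\end{proof}

Call a subgroup $\Pi\subset\Gamma$ \emph{admissible} if it is torsion-free, has finite index, is normalized by $\widehat N$, and acts on $\CC$ by translations. It determines a fibration
\[
f:X=\Pi\backslash\BB\longrightarrow E=\Pi\backslash\CC
\]
over an elliptic curve, with smooth connected fiber $F=f^{-1}(0)$. The finite group $G=\widehat N/(\Pi\cap N)$ acts on $X$. It acts on $E$ by $\pm1$ and on $F$ faithfully.

\subsection{Fibers of large gonality}
We use two known results.
\begin{itemize}
\item[(A)] Let $\Lambda\subset\PGL_3(k)$ be finitely generated and Zariski dense, where $k$ is a number field. For almost all primes $\mathfrak p$ with prime residue field $\mathbb F_p$, the reduction of $\Lambda$ contains $\PSL_3(\mathbb F_p)$ \cite{We}. The Cayley graphs of these reductions, for a fixed generating set, are expanders \cite{SV}.
\item[(B)] Consider Galois covers of a fixed compact hyperbolic orbifold curve whose Cayley graphs are expanders. Their gonality is at least a fixed positive multiple of their degree. This combines the Li--Yau inequality with the Brooks--Burger comparison; see \cite{EHK}.
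\end{itemize}
We also use the exact sequence, for a normal subgroup $K$ of a group $T$,
\begin{equation}\label{five}
H_2(T/K;\ZZ)\longrightarrow K/[K,T]\longrightarrow H_1(T;\ZZ).
\end{equation}

\begin{prop}\label{covers}
For every $\kappa>0$ there are admissible normal subgroups $\Pi_0\subset\Pi_1$ of $\Gamma$ such that, with $M=\Pi_1\cap N$, the following hold.
\begin{itemize}
\item[(i)] $\Pi_0\cap N=[M,N_0]$.
\item[(ii)] Let $\Pi$ be admissible with $\Pi_0\subset\Pi\subset\Pi_1$. Let $\nu$ be the number of points of its fiber $F$ that are fixed by a nontrivial power of $u$ or $v$. Then $\gon(F)>\kappa\nu$.
\end{itemize}
\end{prop}

\begin{proof}
By local rigidity, $\Gamma$ is conjugate into $\PGL_3(k)$ for a number field $k$. Reduce modulo a prime of degree one and large norm $p$. Let $\Pi_1$ consist of the elements of the kernel that act on $\CC$ by translations. It is torsion-free, because $\Gamma$ has finitely many conjugacy classes of torsion elements. Let $F_1$ and $G_1$ be its fiber and its finite group.

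The nontrivial normal subgroups $N$ and $N_0$ of $\Gamma$ are Zariski dense. By (A) and (B), $\gon(F_1)\ge c_0|G_1|$ with $c_0>0$ independent of $p$. The cover $F_1\to F_1/G_1$ has three branch points, so an element $g\ne1$ has at most $3|Z_{G_1}(g)|$ fixed points. If $g$ is a nontrivial power of $u$ or $v$, its reduction is nontrivial. By (A), the size of its conjugacy class then tends to infinity with $p$. So the number $\nu_1$ attached to $F_1$ satisfies $\nu_1/\gon(F_1)\to0$.

Put $M_0=[M,N_0]$. The group $N_0/(M\cap N_0)$ is $\PSL_3(\mathbb F_p)$ or $\PGL_3(\mathbb F_p)$, so its Schur multiplier has bounded order. Apply \eqref{five} to $M\cap N_0\subset N_0$ and use Lemma~\ref{fib}(iii). This bounds $[M:M_0]$ independently of $p$. The group $\Gamma/M_0$ is an extension of a crystallographic group by the finite group $N/M_0$, so it is residually finite. Hence there is a normal subgroup $\Pi_0\subset\Pi_1$ of finite index in $\Gamma$ with $\Pi_0\cap N=M_0$.

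For $\Pi$ as in (ii), the cover $F\to F_1$ is $\widehat N$-equivariant of degree at most $[M:M_0]$. Thus $\nu\le[M:M_0]\nu_1$ and $\gon(F)\ge\gon(F_1)$. This gives (ii) for large $p$.
\end{proof}

\section{Fundamental groups and deformations of quotient surfaces}\label{tools}

In this section a finite group $G$ acts on a smooth projective surface $Z$, and the set $\Phi$ of points with nontrivial stabilizer is finite. We let $S$ be the minimal resolution of $Y=Z/G$, and we put
\[
\cE=\Omega^1_Z\otimes K_Z .
\]

\subsection{Fundamental groups}
Quotient singularities are resolved by trees of spheres, so $\pi_1(S)=\pi_1(Y)$. For a group $\Lambda$ acting on a space, let $\Lambda^t$ be the normal subgroup generated by the elements that have a fixed point.

\begin{theorem}[Armstrong \cite{Ar}]\label{arm}
If $\Lambda$ acts properly discontinuously on a simply connected manifold, then the quotient has fundamental group $\Lambda/\Lambda^t$.
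\end{theorem}

Our groups $\Lambda$ lie in direct products. If $(m,1)\in\Lambda$, and $(s,\beta)\in\Lambda$ has a fixed point, then their commutator satisfies
\begin{equation}\label{comm}
([m,s],1)\in\Lambda^t .
\end{equation}
These are the relations that will kill the group of the fiber.

\subsection{Two criteria for rigidity}

\begin{prop}\label{crit1}
Suppose that every nontrivial stabilizer has order $3$ and acts on the tangent space by scalars. Suppose also that $H^1(Z,T_Z)^G=0$ and that $H^0(Z,\cE)\to\bigoplus_{z\in\Phi}\cE|_z$ is surjective. Then $H^1(S,T_S)=0$.
\end{prop}

\begin{proof}
Let $Z'$ be the blow-up of $Z$ at $\Phi$. Then $S=Z'/G$, and the branch curve $\Delta$ is the disjoint union of the exceptional $(-3)$-curves. Invariant vector fields on $Z'$ descend to the sections of $T_S(-\log\Delta)$. There is an exact sequence
\[
\bigoplus_{z\in\Phi}T_zZ\longrightarrow H^1(Z',T_{Z'})\longrightarrow H^1(Z,T_Z),
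\]
and its outer terms have no invariants. Hence $H^1(S,T_S(-\log\Delta))=0$. By Serre duality, the middle term of
\[
0\to\Omega^1_S\otimes K_S\to\Omega^1_S(\log\Delta)\otimes K_S\to K_S|_\Delta\to0
\]
has no $H^1$. The group $H^1$ of the first term is dual to $H^1(S,T_S)$. So it suffices to show that the residue map is surjective on global sections.

Take linearizing coordinates $z_1,z_2$ at $z\in\Phi$. An invariant section of $\cE$ has the form $(h_1dz_1+h_2dz_2)\otimes(dz_1\wedge dz_2)$ with invariant functions $h_i$. In the coordinates $t=z_1^3$, $w=z_2/z_1$ on $S$, it equals
\[
\frac19\Big((h_1+wh_2)\frac{dt}t+3h_2\,dw\Big)\otimes(dt\wedge dw).
\]
It is therefore logarithmic, with residue $\frac19(h_1(0)+wh_2(0))\,dt\wedge dw$. This identifies $\cE|_z$ with the space of sections of $K_S$ on the exceptional curve, where $K_S$ has degree one. Taking invariants in the assumed surjection finishes the proof.
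\end{proof}

\begin{prop}\label{crit2}
There is an integer $k$, depending only on the linear actions of the stabilizers, with the following property. If $H^1(Z,T_Z)^G=0$ and $H^0(Z,\cE)\to\bigoplus_{z\in\Phi}\cE/\mathfrak m_z^k\cE$ is surjective, then $S$ is rigid.
\end{prop}

\begin{proof}
Let $y\in Y$ be the image of $z\in\Phi$, and let $T^1_y$ be the space of first order deformations of the singularity. Restriction to a punctured neighborhood embeds $T^1_y$ in the local cohomology group $H^2_z(T_Z)$ \cite{Sch}. Since $T^1_y$ has finite dimension, it is killed by $\mathfrak m_z^k$ for some $k$ depending only on the local action.

Let $\xi\in\mathrm{Ext}^1(\Omega^1_Y,\cO_Y)$. It defines a class in $H^1(Z\setminus\Phi,T_Z)$. So the tuple of its local components lies in the kernel of
\[
\bigoplus_{z\in\Phi}H^2_z(T_Z)\longrightarrow H^2(Z,T_Z).
\]
The part of $H^2_z(T_Z)$ killed by $\mathfrak m_z^k$ is $\mathrm{Ext}^2(\cO_Z/\mathfrak m_z^k,T_Z)$. On the sum of these parts, the displayed map is Serre dual to the assumed surjection, so it is injective. Thus the local components of $\xi$ vanish, and $\xi\in H^1(Y,T_Y)=H^1(Z,T_Z)^G=0$. Hence all small deformations of $Y$ are trivial.

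The singularities of $Y$ are rational, so every small deformation $S_t$ of $S$ blows down to a deformation of $Y$ \cite{Wa}. Thus $S_t$ is a resolution of $Y$ with $b_2(S_t)=b_2(S)$, and $S_t\cong S$.
\end{proof}

\subsection{Gonality}
Let $D$ be an effective divisor on a curve $C$ with $\deg D<\gon(C)$. Then $h^0(D)=1$, and Riemann--Roch shows that
\begin{equation}\label{ev}
H^0(C,K_C)\longrightarrow K_C|_D\quad\text{is surjective.}
\end{equation}
The following bound is proved by a standard argument; compare \cite[\S2]{Po}.

\begin{lemma}\label{gon}
If a nonabelian finite simple group $L\not\cong A_5$ acts faithfully on $C$, then $84\gon(C)^2\ge|L|$.
\end{lemma}

\begin{proof}
Let $h$ be a function of degree $d=\gon(C)$. Adjoin its $L$-conjugates to $\CC(h)$ one at a time. We claim that a field so obtained, of degree $e$ over $\CC(h)$, has genus at most $(e-1)^2$. Suppose that the last step had degree $r$. The field also has degree $e$ over the field of the last conjugate. By the Castelnuovo--Severi inequality and induction, its genus is at most
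\[
r(e/r-1)^2+(r-1)(e-1)\le(e-1)^2 .
\]
So we reach an $L$-stable field of genus at most $(d-1)^2$. If $L$ acts trivially on it, then $d\ge|L|$. Otherwise $L$ acts faithfully, the genus is at least two, and the Hurwitz bound applies.
\end{proof}

\section{Construction of simply connected infinitesimally rigid surfaces}\label{conI}

We divide the proof of Theorem~\ref{main1} into three parts. We first give conditions on a finite group that produce a surface of the required kind. We then find such groups, and finally we treat the Galois action.

\subsection{The surfaces}
Let $G$ be a finite group and $x\in G$ an element of order $3$. For $i=1,2$, let $(x,y_i,z_i)$ be a generating triple with product one and orders $(3,a_i,b_i)$. It defines a surjection onto $G$ from the triangle group $T_i$ of type $(3,a_i,b_i)$. Let $K_i$ be the kernel and put $C_i=K_i\backslash\HH$. Set $\nu=|Z_G(x)|/3$ and $\theta_i=\frac23-\frac1{a_i}-\frac1{b_i}$, so that $\deg K_{C_i}=\theta_i|G|$. We assume:
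\begin{itemize}
\item[(a)] $a_i$ and $b_i$ are coprime and at least $7$. In particular, $\theta_i>\frac13$.
\item[(b)] $x$ is not conjugate to $x^{-1}$. No nontrivial element of one of the three sets $\langle x\rangle$, $\langle y_1\rangle\cup\langle z_1\rangle$, $\langle y_2\rangle\cup\langle z_2\rangle$ is conjugate to an element of another.
\item[(c)] $\gon(C_i)>\nu$ for $i=1,2$.
\item[(d)] $K_1=[K_1,T_1]$.
\end{itemize}
Let $G$ act diagonally on $Z=C_1\times C_2$, and let $S$ be the minimal resolution of $Z/G$.

Let $D_i\subset C_i$ be the set of $|G|/3$ points above the first branch point. At each of them, the element that rotates through $2\pi/3$ is a conjugate of $x$. Each conjugate occurs at exactly $\nu$ points. By (b), $\Phi$ consists of the points of $D_1\times D_2$ at which the two conjugates agree. Hence all stabilizers act by scalars, and $S$ contains $\nu$ exceptional $(-3)$-curves. Writing $\Delta$ for their sum, $K_S$ is the pullback of $K_{Z/G}$ minus $\frac13\Delta$. Therefore
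\begin{equation}\label{inv}
c_1^2(S)=2\theta_1\theta_2|G|-\tfrac13\nu,\qquad e(S)=\theta_1\theta_2|G|+\tfrac53\nu .
\end{equation}

\begin{lemma}\label{sc1}
$S$ is simply connected.
\end{lemma}

\begin{proof}
We have $Z/G=\Lambda\backslash(\HH\times\HH)$ with $\Lambda=T_1\times_GT_2$. Let $\xi_i\in T_i$ be the first generator. By (a), its conjugates generate $T_i$. The element $(\xi_1,\xi_2)\in\Lambda$ has a fixed point, and $\Lambda$ surjects onto both factors. So every conjugate of $\xi_i$ is the $i$th coordinate of an element of $\Lambda$ with a fixed point.

The group $K_1\cap\Lambda^t$ is normal in $T_1$. By \eqref{comm} it contains $[K_1,T_1]$, which is $K_1$ by (d). Also $\Lambda^t$ surjects onto $\Lambda/K_1=T_2$. Thus $\Lambda^t=\Lambda$, and Theorem~\ref{arm} applies.
\end{proof}

\begin{lemma}\label{rig1}
$H^1(S,T_S)=0$.
\end{lemma}

\begin{proof}
We check the hypotheses of Proposition~\ref{crit1}. The space $H^1(C_i,T_{C_i})^G$ is dual to the space of quadratic differentials on $\PP^1$ with at most simple poles at three points, which is zero. By the K\"unneth formula, $H^1(Z,T_Z)^G=0$.

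We have $\cE=(K_{C_1}^2\boxtimes K_{C_2})\oplus(K_{C_1}\boxtimes K_{C_2}^2)$. By symmetry it is enough to treat the first summand. Since $\theta_1>\frac13$, we have $\deg(2K_{C_1}-D_1)>\deg K_{C_1}$. So for each $p\in D_1$ there is a quadratic differential that is nonzero at $p$ and vanishes on the rest of $D_1$. The curve $\{p\}\times C_2$ contains $\nu$ points of $\Phi$. By (c) and \eqref{ev}, holomorphic $1$-forms on $C_2$ take arbitrary values at these points. Sums of products of such sections take arbitrary values on $\Phi$.
\end{proof}

\begin{lemma}\label{ample}
$K_S$ is ample. The only irreducible curves $C$ with $K_S\cdot C=1$ are the components of $\Delta$.
\end{lemma}

\begin{proof}
Let $F_i$ be the class of a fiber of $S\to C_i/G$. The fiber over the first branch point is $3R_i+\Delta$ with $R_i$ irreducible. The other two special fibers have multiplicities $a_i$ and $b_i$. Numerically,
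\[
K_S\equiv\theta_1F_1+\theta_2F_2-\tfrac13\Delta\equiv(\theta_1-\tfrac13)F_1+\theta_2F_2+R_1 .
\]
If $F_1\cdot C>0$, then $C\ne R_1$ and $a_1b_1$ divides $F_1\cdot C$. Hence
\[
K_S\cdot C\ge(\theta_1-\tfrac13)a_1b_1=\tfrac13\big((a_1-3)(b_1-3)-9\big)>1 .
\]
The case $F_2\cdot C>0$ is the same. The remaining curves are the components of $\Delta$, on which $K_S$ has degree one. The expression for $K_S$ now gives $K_S^2>0$, and Nakai's criterion applies.
\end{proof}

\subsection{The groups}
Let $q=3^m$ with $m>1$ odd, and put $L=\PSL_2(\mathbb F_q)$. This is a simple group of order $q(q^2-1)/2$ with Schur multiplier $\ZZ/2$. The element $\bar x=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ has order $3$ and centralizer of order $q$. It is not conjugate to its inverse, because $-1$ is not a square in $\mathbb F_q$.

\begin{lemma}\label{triple}
Let $a,b\ge7$ be coprime, each dividing $(q-1)/2$ or $(q+1)/2$. Suppose that $3$ has multiplicative order $m$ or $2m$ modulo some prime factor of $ab$. Then $\bar x$ is the first element of a generating triple of $L$ with product one and orders $(3,a,b)$.
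\end{lemma}

\begin{proof}
Let $\alpha\ne\beta$ be traces of elements of orders $a$ and $b$ in $L$, and put $\gamma=\beta-\alpha$. The matrix $\bar y=\left(\begin{smallmatrix}\alpha&-1/\gamma\\\gamma&0\end{smallmatrix}\right)$ has trace $\alpha$, and $\bar x\bar y$ has trace $\beta$. So the orders are as required. They are pairwise coprime, so $\langle\bar x,\bar y\rangle$ is perfect. It is not $A_5$. By Dickson's classification it is isomorphic to $\PSL_2(\mathbb F_{3^j})$ with $j\mid m$. The given prime divides $3^{2j}-1$, which forces $j=m$.
\end{proof}

\begin{prop}\label{groups}
Let $G_0$ be a finite quotient, possibly trivial, of the triangle group of type $(3,11,13)$. For every sufficiently large odd multiple $m$ of $15$, there is a central extension $G$ of $G_0\times L$ with two triples satisfying \textup{(a)--(d)}. Both triples project to the standard triple of $G_0$.
\end{prop}

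\begin{proof}
By Zsigmondy's theorem there are primes $r$ and $s$ modulo which $3$ has orders $m$ and $2m$. They are at least $31$. The primes $11,13,r$ divide $(q-1)/2$, and $7,s$ divide $(q+1)/2$. Lemma~\ref{triple} gives triples in $L$ of orders $(3,11r,13)$ and $(3,s,7)$. Pair each of them with the triple of $G_0$. When $|L|>|G_0|$, both resulting triples generate $G_0\times L$.

The triangle group $T_1$ of type $(3,11r,13)$ is perfect. Let $K'$ be the kernel of $T_1\to G_0\times L$, and put
\[
K_1=[K',T_1],\qquad G=T_1/K_1 .
\]
Since $T_1$ is perfect, the three subgroups lemma gives (d). The group $G$ is a perfect central extension of $G_0\times L$. By \eqref{five}, the kernel $K'/K_1$ is a quotient of $H_2(G_0;\ZZ)\times\ZZ/2$. So the kernel $J$ of $G\to L$ has order bounded independently of $m$.

Let $(x,y_1,z_1)$ be the images of the generators of $T_1$. Lift the second triple to $(x,y,z)$ with product one. Write $y=y'y''$ and $z=z'z''$, where $y''$ and $z''$ are the $\{7,13\}$-parts of $y$ and $z$. The elements $y''$ and $z'$ map to $1$ in $G_0\times L$, so they are central. Put $y_2=y'z'$ and $z_2=y''z''$. Then $xy_2z_2=1$, and the orders of $y_2$ and $z_2$ are coprime multiples of $s$ and $7$. The triple generates $G$ modulo its center. As $G$ is perfect, it generates $G$. This proves (a).

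The groups $\langle x\rangle,\langle y_1\rangle,\langle z_1\rangle$ inject into $L$, with orders $3,11r,13$. The images of $\langle y_2\rangle$ and $\langle z_2\rangle$ in $L$ have orders $s$ and $7$. Since $x$ maps to $\bar x$, we obtain (b).

Finally, $\nu\le|J|q/3$, while Lemma~\ref{gon} gives
\[
\gon(C_i)\ge\gon(C_i/J)\ge\sqrt{q(q^2-1)/168}.
\]
So (c) holds for large $m$.
\end{proof}

Take $G_0=1$. Lemmas~\ref{sc1}--\ref{ample} and formula \eqref{inv} then prove the first assertion of Theorem~\ref{main1}.

\begin{remark}
For a specific example, take $G=\PSL_2(\mathbb F_{3^9})$ with triples of orders $(3,14,19)$ and $(3,13,757)$. These exist by Lemma~\ref{triple}, and (a)--(c) are checked as above, with $\nu=3^8$. If (d) failed, then $T_1\to G$ would lift to $\mathrm{SL}_2(\mathbb F_{3^9})$. This is impossible, because an involution of $T_1$ would map to an element of order $4$.
\end{remark}

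\subsection{The Galois action}
Fix $\sigma\ne1$. The absolute Galois group acts faithfully on the isomorphism classes of triangle curves of any given hyperbolic type \cite{GJ}. So there is a Galois cover $C_*\to\PP^1$ of type $(3,11,13)$, with group $G_*$, such that $C_*^\sigma\not\cong C_*$.

Choose a prime $p>|G_*|$. The maximal unramified abelian cover of $C_*$ of exponent $p$ is Galois over $\PP^1$. Its group $G_0$ is an extension of $G_*$ by $V=H_1(C_*;\ZZ/p)$. The group $G_*$ acts faithfully on $V$. It has no invariant vectors, since $C_*/G_*=\PP^1$. So $G_0$ has trivial center.

Apply Proposition~\ref{groups} to $G_0$, and let $S$ be the resulting surface. It is defined over $\overline\QQ$, since triangle curves are. The kernel of $G\to G_0\times L$ is the center of $G$, and $V\times L$ is characteristic in $G_0\times L$. Hence the kernel $J_*$ of $G\to G_*$ is characteristic. Moreover $C_i/J_*\cong C_*$ for both $i$.

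Suppose that $S\cong S^\sigma$. By Lemma~\ref{ample}, the isomorphism takes $\Delta$ to $\Delta^\sigma$. The universal covers of their complements are complements of discrete subsets of $\HH\times\HH$. So the isomorphism lifts to an automorphism of $\HH\times\HH$ that conjugates one lattice to the other. It preserves or exchanges the two factors, and the groups $K_i$ are the intersections of the lattice with the factors. We obtain an isomorphism $C_1\cong C_i^\sigma$ for some $i$, equivariant up to an automorphism of $G$. Dividing by $J_*$ gives $C_*\cong C_*^\sigma$, a contradiction. This completes the proof of Theorem~\ref{main1}.\qed

\section{Construction of simply connected rigid surfaces with positive signature}\label{conII}

We now prove Theorem~\ref{main2}, in the notation of Section~\ref{ball}. We twist the fibration at four fibers and let the distance between them grow.

Choose $k$ so that Proposition~\ref{crit2} applies whenever all stabilizers are cyclic of order dividing $24$. Fix $\Pi_0$, $\Pi_1$ and $M$ as in Proposition~\ref{covers} with $\kappa=3k$, and put $M_0=[M,N_0]$. Since $\Pi_0$ and $N$ are normal in $\Gamma$,
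\begin{equation}\label{cent}
[\Pi_0,N]\subset\Pi_0\cap N=M_0 .
\end{equation}

\subsection{The twisted fibrations}
Choose $\tau_1,\tau_2\in\Pi_0$ that translate $\CC$ by $\mathbb R$-independent vectors $\lambda_1,\lambda_2$. Divide $\CC$ by the group generated by the half-turns about $0$, $\lambda_1$, $\lambda_1+\lambda_2$, $\lambda_2$. The quotient is a sphere with four cone points of order two. Raise their orders to $24,24,8,8$. The new orbifold is $A\backslash\HH$, where
\[
A=\langle\beta_1,\dots,\beta_4\mid\beta_1^{24},\ \beta_2^{24},\ \beta_3^8,\ \beta_4^8,\ \beta_1\beta_2\beta_3\beta_4\rangle .
\]
There is a branched covering $\psi:\HH\to\CC$ under which the $\beta_i$ become the four half-turns.

For $n\ge1$, put
\[
g_1=u,\quad g_2=\tau_1^nu^{-1}\tau_1^{-n},\quad g_3=(\tau_1\tau_2)^nv(\tau_1\tau_2)^{-n},\quad g_4=\tau_2^nv^{-1}\tau_2^{-n}.
\]
The group $\Pi_0\widehat N/M_0$ is the semidirect product of the translation lattice $\Pi_0/M_0$ with $\widehat N/M_0$. In it, $g_1g_2$ and $g_3g_4$ are the translations by $-2n\lambda_1$ and $2n\lambda_1$. So $\beta_i\mapsto g_i$ defines a homomorphism $\rho_n:A\to\Pi_0\widehat N/M_0$. Define
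\begin{align*}
\widetilde Z_n&=\{(b,h)\in\BB\times\HH:\ \varphi(b)=n\psi(h)\},\\
\Lambda_n&=\{(\gamma,\beta)\in\Gamma\times A:\ \gamma\in\rho_n(\beta)M\}.
\end{align*}
The critical values of $n\psi$ lie in the $\Pi_0$-orbit of $0$, which misses $\Sigma$. So $\widetilde Z_n$ is smooth. The group $\Lambda_n$ acts on it properly discontinuously.

\begin{lemma}\label{sc2}
The surface $Y_n=\Lambda_n^t\backslash\widetilde Z_n$ is simply connected.
\end{lemma}

\begin{proof}
The group $\Lambda_n^t$ is generated by elements with fixed points. By Theorem~\ref{arm}, it suffices to show that $\widetilde Z_n$ is simply connected. The projection $\widetilde Z_n\to\HH$ is locally trivial with connected fibers off a discrete set, and every fiber has a component of multiplicity one. So $\pi_1(\widetilde Z_n)$ is generated by loops in a general fiber, as in \cite[Lemma 1.5]{No}.

Such a loop, viewed in $\BB$, contracts in $\varphi^{-1}(D)$ for a large disk $D$. Cut $D$ along disjoint arcs joining the critical values of $n\psi$ to $\partial D$, avoiding $\Sigma$ and the base point. The result $D'$ is simply connected, and $\varphi^{-1}(D')\subset\varphi^{-1}(D)$ is a homotopy equivalence. A branch of the inverse of $n\psi$ over $D'$ embeds $\varphi^{-1}(D')$ in $\widetilde Z_n$. So the loop contracts in $\widetilde Z_n$.
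\end{proof}

\begin{lemma}\label{finite}
The group $M_n=\Lambda_n^t\cap M$ contains $M_0$ and is normalized by $\Pi_0\widehat N$. Moreover,
\[
\Lambda_n^t=\{(\gamma,\beta):\ \gamma\in\rho_n(\beta)M_n\}.
\]
\end{lemma}

\begin{proof}
Let $s=\delta u^2\delta^{-1}$ with $\delta\in N$. Since $u$ and $v$ generate $\widehat N$, there is $\alpha\in A$ with $\rho_n(\alpha)\equiv\delta$ modulo $\Pi_0$. Put $\beta=\alpha\beta_1^2\alpha^{-1}$. By \eqref{cent}, $\rho_n(\beta)\equiv s$ modulo $M_0$, so $(s,\beta)\in\Lambda_n$. This element has a fixed point by Lemma~\ref{fib}(iii). The same argument applies to the conjugates of $v^2$, with $\beta_3$ in place of $\beta_1$. Now \eqref{comm} gives $[M,N_0]\subset M_n$.

By \eqref{cent}, $\Pi_0$ normalizes $M_n$. So do the $g_i$, and hence so do $u$ and $v$. Finally, each $(g_i,\beta_i)$ has a fixed point and so lies in $\Lambda_n^t$. These elements together with $M_n$ generate $\Lambda_n^t$, which gives the formula.
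\end{proof}

There are finitely many groups between $M_0$ and $M$. From now on we restrict $n$ to an infinite set on which $M_n$ is constant. The group $\Pi=M_n\Pi_0$ is admissible, and $\Pi\cap N=M_n$. Let $f:X\to E$, $F$ and $G$ be attached to it as in Section~\ref{ball}.

The surjection $A\to G$ that sends the $\beta_i$ to $u,u^{-1},v,v^{-1}$ does not depend on $n$. Let $B$ be the quotient of $\HH$ by its kernel. The map $n\psi$ descends to a $G$-equivariant map $\psi_n=[n]\circ\psi_1:B\to E$. By Lemma~\ref{finite},
\[
Y_n=Z_n/G,\qquad Z_n=\{(x,b)\in X\times B:\ f(x)=\psi_n(b)\}.
\]
Write $r:Z_n\to X$ and $h:Z_n\to B$ for the projections.

Let $R\subset B$ be the set of points with nontrivial stabilizer. The stabilizer $G_b$ of $b\in R$ is conjugate to $\langle u\rangle$ or $\langle v\rangle$. If its order is $2e$, then $\psi_n$ has ramification index $e$ at $b$, and $\psi_n(b)=0$. Elsewhere $\psi_n$ is unramified. So $h^{-1}(b)=F$ for $b\in R$, and $\Phi$ is the union of the finite sets $\Phi_b\subset F$ of points with nontrivial $G_b$-stabilizer. By Proposition~\ref{covers},
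\begin{equation}\label{small}
3k|\Phi_b|<\gon(F)\le\deg K_F .
\end{equation}
Let $S_n$ be the minimal resolution of $Y_n$. It is simply connected by Lemma~\ref{sc2}.

\begin{lemma}\label{chern}
The number $9\chi(S_n)-c_1^2(S_n)$ does not depend on $n$, and $c_1^2(S_n)\to\infty$.
\end{lemma}

\begin{proof}
With $d=\deg\psi_n=n^2\deg\psi_1$, we have
\[
e(Z_n)=d\,e(X)+e(F)e(B),\qquad c_1^2(Z_n)=d\,c_1^2(X)+2e(F)e(B).
\]
The invariants of $S_n$ are obtained by dividing by $|G|$ and adding contributions from the singular points. These contributions depend only on the actions of $G$ on $F$ and $B$. Now use $c_1^2(X)=3e(X)>0$ and $3e-c_1^2=4(9\chi-c_1^2)$.
\end{proof}

\subsection{Rigidity}
Up to a positive constant, the holomorphic bisectional curvature of the ball is $-(|\xi|^2|\eta|^2+|\langle\xi,\eta\rangle|^2)$. We use two standard consequences. First, $\Omega^1_X$ is Nakano positive, which underlies the vanishing theorem of \cite{CV}. Second, for a smooth curve $C\subset X$, every line subbundle of $T_X|_C$ has degree at most $-\frac13K_X\cdot C$.

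Put $\cE_0=r^*\Omega^1_X\otimes K_{Z_n}=r^*(\Omega^1_X\otimes K_X)\otimes h^*K_B$. It is a subsheaf of $\cE$, with quotient $K_{Z_n}\otimes h^*\Omega^1_{B/E}$.

\begin{lemma}\label{van}
Let $\mathcal L$ be a line bundle on $B$. Then $H^1(Z_n,\cE_0\otimes h^*\mathcal L)=0$ for large $n$.
\end{lemma}

\begin{proof}
Let $f_n:X_n\to E$ be the pullback of $f$ by $[n]$. Then $X_n$ is an unramified cover of $X$, and $|df_n|=O(1/n)$ in the complex hyperbolic metric. Push forward along the finite map $Z_n\to X_n$. The group in question becomes
\[
H^1\big(X_n,\ K_{X_n}\otimes\Omega^1_{X_n}\otimes f_n^*\mathcal W\big),\qquad\mathcal W=\psi_{1*}(K_B\otimes\mathcal L).
\]
For a fixed Hermitian metric on $\mathcal W$, the curvature of $f_n^*\mathcal W$ is $O(1/n^2)$. So $\Omega^1_{X_n}\otimes f_n^*\mathcal W$ is Nakano positive for large $n$, and Nakano's vanishing theorem applies.
\end{proof}

\begin{lemma}\label{rig2}
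$S_n$ is rigid for large $n$.
\end{lemma}

\begin{proof}
We check the two hypotheses of Proposition~\ref{crit2}. Let $\mathcal N$ be the cokernel of $T_B\to\psi_n^*T_E$. There is an exact sequence
\[
0\to T_{Z_n}\to r^*T_X\to h^*\mathcal N\to0 .
\]
By Lemma~\ref{van} and Serre duality, $H^1(r^*T_X)=0$. So $H^1(T_{Z_n})$ is a quotient of $H^0(B,\mathcal N)$. Near $b\in R$, write $\psi_n$ as $t=s^e$. A generator of $G_b$ multiplies $s$ by a primitive $2e$th root of unity $\zeta$. The stalk $\mathcal N_b$ has basis $s^j\partial_t$ for $0\le j\le e-2$, with weights $\zeta^{j-e}\ne1$. Hence $H^1(T_{Z_n})^G=0$.

For the second hypothesis, put
\[
\cQ=\cE/\cE_0(-k\,h^*R),\qquad\cQ_0=\cE_0/\cE_0(-k\,h^*R).
\]
By Lemma~\ref{van}, $H^0(\cE)\to H^0(\cQ)$ is surjective. So we may work near one fiber $F=h^{-1}(b)$. Let $W$ be a union of small holomorphic disks transverse to $F$ at the points of $\Phi_b$. The sheaf $\cQ|_{kW}$ surjects onto $\bigoplus_{z\in\Phi_b}\cE/\mathfrak m_z^k\cE$. It remains to show that $H^0(\cQ)\to\cQ|_{kW}$ is surjective.

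The sheaf $\cQ_0$ is filtered by copies of $\mathcal V=(\Omega^1_X\otimes K_X)|_F$. The group $H^1(F,\mathcal V(-k\Phi_b))$ is dual to $H^0(F,T_X|_F(k\Phi_b))$. A nonzero section would give a line subbundle of $T_X|_F$ of degree at least $-k|\Phi_b|$. By \eqref{small}, this exceeds $-\frac13K_X\cdot F$, which is impossible. Therefore $H^1(\cQ_0(-kW))=0$. It follows that $H^0(\cQ_0)\to\cQ_0|_{kW}$ is surjective and that $H^1(\cQ_0)=0$. In particular, every section of $\cQ/\cQ_0$ lifts to $\cQ$.

The quotient $\cQ/\cQ_0$ is the restriction of the relative canonical bundle to $(e-1)F$. Holomorphic $1$-forms on $F$ extend to nearby fibers. By \eqref{ev} and \eqref{small}, they surject onto $K_F|_{k\Phi_b}$. By Nakayama's lemma, the sections of $\cQ/\cQ_0$ surject onto $(\cQ/\cQ_0)|_{kW}$. Together with the previous paragraph, this gives the required surjectivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
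For large $n$ in our infinite set, $S_n$ is simply connected and rigid. By Lemma~\ref{chern}, these surfaces lie on one line $c_1^2=9\chi-c$ and have unbounded $c_1^2$. They are of general type once $c_1^2>9$, and a rigid surface of general type is minimal \cite{BC}.

The local monodromies $u$ and $u^{-1}$ rotate the fiber in opposite senses at a common fixed point. So $Y_n$ has a singularity of type $A_{23}$, and $S_n$ contains $(-2)$-curves. By Burns and Wahl \cite{BW}, each such curve contributes a dimension to $H^1(S_n,T_{S_n})$. Thus $S_n$ is not infinitesimally rigid.
\end{proof}

\begin{remark}
By \eqref{inv}, the surfaces of Section~\ref{conI} have signature $-11\nu/9$. We do not know whether a simply connected surface of general type with positive signature can be infinitesimally rigid. To obtain one by the method of this section, one would need local monodromies that create no $(-2)$-curves.
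\end{remark}

\end{document}
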